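\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\begin{document}

\title{Stationary vortices and vortex sheets: Rigidity up to the speed of sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stationary planar flow of an ideal fluid with nonnegative vorticity, at rest at infinity, is radially symmetric as long as its Mach number does not exceed one. The fluid may be a gas with variable entropy or an incompressible fluid with variable density. The flow is only assumed to have locally bounded variation, so it may contain vortex sheets, and its total circulation may be infinite. The sonic threshold is optimal: there are non-circular stationary vortex sheets of constant strength with maximal Mach number arbitrarily close to one. The proof rests on a balance of momentum between the two ends of each chord of a streamline.
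\end{abstract}

\maketitle

\section{Introduction}

A stationary flow of an ideal fluid in $\R^2$ is a weak solution of
\begin{gather}
\dv(\rho v)=0,\qquad \dv(\rho v\otimes v)+\nabla p=0,\label{euler}\\
\dv(\rho Bv)\le 0,\qquad \dv(\rho Sv)\ge 0.\label{entropy}
\end{gather}
The unknowns are the velocity $v$, the pressure $p$ and the entropy $S$. The density $\rho$, the Bernoulli function $B$ and the Mach number $M\ge0$ are determined by the enthalpy $h(p,S)$ through
\[
\rho^{-1}=h_p,\qquad B=\tfrac12|v|^2+h,\qquad M^2=-\rho^2|v|^2h_{pp}.
\]
We assume that $h$ is $C^3$ on a product of two open intervals, that $h_p>0$, and that one of the following holds.
\begin{itemize}
\item \emph{Gas with a convex equation of state:} $h_{pp}<0<h_{ppp}$. The basic example is the polytropic gas, $h=Sp^{1-1/\gamma}$ with $\gamma>1$.
\item \emph{Incompressible fluid:} $h=Sp$. Here $S=1/\rho$ and $M\equiv0$.
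\end{itemize}
Stationary entropy solutions of the full compressible Euler system satisfy \eqref{entropy}, with equality in the first relation. For barotropic flows ($S$ constant) and for incompressible flows, the second relation is an equality and the first is the local energy inequality. The vorticity is $\omega=\pa_xv_2-\pa_yv_1$. It is allowed to be a measure, and its part carried by curves is a vortex sheet.

A flow along concentric circles solves \eqref{euler}--\eqref{entropy} when its pressure balances the centrifugal force. For an incompressible fluid of constant density, G\'omez-Serrano--Park--Shi--Yao \cite{GPSY2} proved a converse: a stationary vortex sheet of positive strength, made of finitely many smooth curves, consists of concentric circles. It is natural to ask how general this phenomenon is.

\begin{question}
In which ideal fluids, and at which speeds, must a stationary vortex of one sign be radially symmetric?
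\end{question}

Our main result is that it must be, in all the fluids above, as long as the flow is nowhere supersonic.

\begin{theorem}\label{thmA}
Let $(v,p,S)$ be a solution of \eqref{euler}--\eqref{entropy} with locally bounded variation and nonnegative vorticity. Assume that it is at rest at infinity, for instance with $|v(z)|=O(|z|^{-\beta})$ for some $\beta>\frac12$. (The precise hypotheses are \textup{\textbf{(H1)}--\textbf{(H3)}} in Section~\ref{sec2}.)

If $M\le1$ almost everywhere, then there are a point $z_*$ and a function $q\geq0$ such that $p$ is radial about $z_*$ and
\[
v(z)=q(|z-z_*|)\,\frac{(z-z_*)^\perp}{|z-z_*|}.
\]
Moreover, unless $v\equiv0$, there is a closed disk centered at $z_*$, possibly a single point, such that $v=0$ in the disk, while outside it $v\neq0$ almost everywhere and $\rho,S$ are radial.
\end{theorem}

No assumption is made on the stagnation points, on the topology of the streamlines, or on the number and shape of the sheets. The entropy of the fluid at rest in the central disk is arbitrary, so it cannot be expected to be radial. The next theorem shows that the bound on $M$ cannot be relaxed.

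\begin{theorem}\label{thmB}
Consider a polytropic gas with any $\gamma>1$, and let $1\le M_1<M_2$. For every sufficiently large integer $m$, there is an isentropic solution of \eqref{euler}--\eqref{entropy} satisfying \textup{\textbf{(H1)}--\textbf{(H3)}}, with $M_1<\sup M<M_2$, whose vorticity is a vortex sheet of constant positive strength on an analytic, convex, $m$-fold symmetric curve that is not a circle.
\end{theorem}

\subsection{Brief history of the incompressible problem}
The following results all concern fluids of constant density. Fraenkel \cite{Fraenkel} showed that a simply connected stationary vortex patch is a disk. G\'omez-Serrano--Park--Shi--Yao \cite{GPSY1} treated general nonnegative patches and smooth compactly supported vorticities, and then vortex sheets \cite{GPSY2}. Fan--Wang--Zhan \cite{FWZ} allowed patches bounded by arbitrary Jordan curves, and recently Fan--Wang--Xie--Zhan \cite{FWXZ} reached nonnegative vorticities in $C^1\cap L^1\cap L^\infty$. The papers \cite{GPSY1,GPSY2,FWZ,FWXZ} also cover uniformly rotating solutions, which are not considered here. Rigidity under hypotheses on the stagnation set, instead of a sign, is due to Hamel--Nadirashvili \cite{HN}, Ruiz \cite{Ruiz}, Wang--Zhan \cite{WZ} and De Regibus--Esposito--Ruiz \cite{DER}.

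Theorem~\ref{thmA} contains the stationary case of the results for nonnegative vorticity just quoted (see Remark~\ref{rem}). It goes beyond them already at constant density, since it allows sheets and distributed vorticity together, as well as infinite circulation. The sign condition cannot be omitted \cite{GPS,EFR}, and the condition at infinity cannot be replaced by boundedness of $v$ \cite{Stuart}. We do not know whether the rate of decay in \textbf{(H3)} is necessary.

\subsection{Compressible vortices}
Steady vortex sheets in a gas, enclosing fluid at rest, were computed by Moore--Pullin \cite{MP} and Ardalan--Meiron--Pullin \cite{AMP} for pairs and arrays of vortices. They used the hodograph method, which goes back to Chaplygin (see \cite{Bers}). Small corrugations of the compressible potential vortex were already considered by Taylor \cite{Taylor}. Theorem~\ref{thmB} is a short application of these classical ideas.

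We are not aware of an earlier rigidity theorem of this kind for a gas. The arguments of \cite{GPSY1,GPSY2,FWXZ}, like that of Lions \cite{Lions}, combine a dilation identity with the isoperimetric inequality. The dilation identity involves $\rho|v|^2+2p$. This quantity is constant along the streamlines of an incompressible flow, but not along those of a gas, so we take another route.

\subsection{Structure of the proof}
Let $\psi$ be the stream function. A horizontal line cuts the sublevel sets of $\psi$ into intervals, which we call wells. The sign of $\omega$ forces the two ends of a well to lie on the same streamline, so they carry the same $B$ and $S$. For two such states that are not supersonic, there is a nonnegative quantity $E$ that vanishes only when they coincide.

We test the momentum equation with a horizontal vector field that approximately moves each well according to the position of its midpoint. This is the motion behind Brock's continuous Steiner symmetrization \cite{Brock}, which was applied to stationary problems in \cite{CHVY,GPSY1,WZ,FWZ,DER}. We do not carry out a symmetrization, and we do not need an elliptic equation of semilinear type. Instead we regularize the field by running maxima of $\psi$ and compute the resulting identity directly.

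Each well contributes the quantity $E$ between the state at one end and the mirror image of the state at the other. The places where wells merge contribute with the same sign. The total is bounded by a flux of momentum through two distant lines, which tends to zero. Hence almost every chord meets its streamline at equal angles, and the streamlines are circles.

\subsection{Organization of the paper}
Section~\ref{sec2} gives the hypotheses and the basic properties of the stream function. Section~\ref{sec3} describes the flow along a generic line. The main inequality is proved in Section~\ref{sec4}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec5} and~\ref{sec6}.

\subsection{Notations}
Points are $z=(x,y)$, identified with complex numbers when convenient. We write $(a,b)^\perp=(-b,a)$, $\nabla^\perp=(-\pa_y,\pa_x)$, and $D_R$ for the disk of radius $R$ about the origin. A \emph{state} is a triple $U=(v,p,S)$. Its mirror image is $\overline U=((v_1,-v_2),p,S)$.

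\section{Equations for a stationary flow}\label{sec2}

We assume the following.

\textbf{(H1)} $U=(v,p,S)$ belongs to $BV_{\rm loc}\cap L^\infty_{\rm loc}(\R^2)$, and on each bounded set $(p,S)$ takes values in a compact subset of the domain of $h$.

\textbf{(H2)} The measure $\omega$ is nonnegative.

\textbf{(H3)} As $|z|\to\infty$ we have $v\to0$, $p\to p_\infty$ and $\rho\to\rho_\infty>0$. In addition, there are $\theta<1$ and $C$ such that $\int_{D_R}|v|^2\le CR^\theta$ for all $R\ge1$.

In particular $\rho$ lies between two positive constants. The last condition in \textbf{(H3)} holds if $|v|=O(|z|^{-\beta})$ with $\beta>\frac12$, or if $v\in L^s$ with $2\le s<4$.

\begin{remark}\label{rem}
Take $\rho\equiv1$. For a stationary vorticity $0\le\omega\in L^1\cap L^\infty$, the Biot--Savart velocity and the pressure belong to $W^{1,s}$ for all $2<s<\infty$, so \eqref{entropy} and \textup{\textbf{(H1)}--\textbf{(H3)}} hold. They also hold for the stationary sheets of \cite{GPSY2}. There $v$ is bounded, tangent to the sheet $\Gamma$ and $O(1/|z|)$ at infinity, $B$ is locally constant off $\Gamma$, and $|\nabla v|\le C\operatorname{dist}(\cdot,\Gamma)^{b-1}$ near $\Gamma$ for some $b>0$.
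\end{remark}

Until the end of Section~\ref{sec5} we assume $M\le1$ and $v\not\equiv0$. (If $v\equiv 0$, then $p$ is constant.) The bound on $M$ enters only through the next lemma, which is the classical convexity property of subsonic flow \cite{Bers}.

\begin{lemma}\label{lem_E}
Let $U,U'$ be states with the same $B$ and $S$, and with Mach numbers at most one. Then
\[
E(U,U'):=p-p'+\rho\, v\cdot(v-v')\ge0,
\]
with equality only if $U=U'$. In particular, $(\rho v-\rho'v')\cdot(v-v')=E(U,U')+E(U',U)>0$ if $U\neq U'$.
\end{lemma}

\begin{proof}
Fix $B$ and $S$, and let the pressure vary between $p$ and $p'$. The speed $q=\sqrt{2(B-h)}$ is a strictly decreasing function of the pressure. The function $\rho^{-2}(1-M^2)=h_p^2+q^2h_{pp}$ has derivative $q^2h_{ppp}$ with respect to the pressure. For a gas it is thus strictly increasing, and so $M<1$ in the interior of the interval. This is trivially true in the incompressible case.

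Using $q$ as the parameter and setting $j=\rho q$, we have $dp/dq=-j$ and $dj/dq=\rho(1-M^2)>0$. The lemma follows from
\[
E(U,U')=\int_{|v|}^{|v'|}\big(j(q)-j(|v|)\big)\,dq+\rho\,\big(|v||v'|-v\cdot v'\big).\qedhere
\]
\end{proof}

By \eqref{euler} there is a Lipschitz function $\psi$ such that
\begin{equation}\label{stream}
\rho v=\nabla^\perp\psi,\qquad \dv(\rho^{-1}\nabla\psi)=\omega\ge0.
\end{equation}

\begin{lemma}\label{lem_top}
For every $t\in\R$, each connected component $K$ of $\{\psi<t\}$ is bounded and has connected boundary.
\end{lemma}

\begin{proof}
Suppose that $K$ is unbounded. We use Carleman's method. Let $\phi=(\psi-t)_+$ and $\mathcal D(R)=\int_{D_R}\rho^{-1}|\nabla\phi|^2$. For large $R$ the function $\phi$ vanishes somewhere on $\pa D_R$, so $\|\phi\|_{L^2(\pa D_R)}\le2R\|\pa_\tau\phi\|_{L^2(\pa D_R)}$, where $\pa_\tau$ is the tangential derivative. Testing \eqref{stream} with $\phi$ in $D_R$ and using $\rho\to\rho_\infty$, we get for almost every large $R$
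\[
\mathcal D(R)\le\int_{\pa D_R}\rho^{-1}\phi\,|\pa_n\phi|\le(1+o(1))\,R\,\mathcal D'(R).
\]
If $\mathcal D\not\equiv0$, it grows faster than $R^\theta$, contrary to \textbf{(H3)}. Hence $\psi\le t$ everywhere. Testing \eqref{stream} with $e^\psi\xi^2$ now gives $\int e^\psi\xi^2|\nabla\psi|^2\le C\int|\nabla\xi|^2$ for all $\xi\in C_c^1$. With logarithmic cutoffs $\xi$ we find $v\equiv0$, which was excluded.

If a Jordan curve lies in $K$, then $\psi<t$ inside it by the weak maximum principle for \eqref{stream}, so its interior lies in $K$. Thus $K$ is a bounded simply connected planar domain, and $\pa K$ is connected.
\end{proof}

\begin{lemma}\label{lem_bern}
Let $\sigma$ be either $B$ or $S$. Then $\dv(\sigma\rho v)=0$, and there is a locally Lipschitz function $\Phi$ with $\nabla\Phi=\sigma\nabla\psi$. For almost every $t$, $\Phi$ is constant on the boundary of each component of $\{\psi<t\}$.
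\end{lemma}

\begin{proof}
By \eqref{entropy}, $\mu=\dv(\sigma\rho v)$ is a measure of one sign. For a component $K$ of $\{\psi<t\}$, the function $(t-\psi)1_K$ is Lipschitz with compact support. Testing with it gives $\int_K(t-\psi)\,d\mu=0$, because $v\cdot\nabla\psi=0$. The sets $K$ cover the plane, so $\mu=0$ and $\Phi$ exists.

The map $(\psi,\Phi):\R^2\to\R^2$ has zero Jacobian, so its image is a null set by the area formula. By Fubini's theorem, $\Phi(\{\psi=t\})$ is a null subset of $\R$ for almost every $t$. For such $t$, $\Phi$ is constant on the connected set $\pa K$.
\end{proof}

\section{Restriction to horizontal lines}\label{sec3}

We write the first component of the momentum equation as
\begin{equation}\label{mom}
\pa_x\Pi_1+\pa_y\Pi_2=0,\qquad \Pi_1:=p-p_\infty+\rho v_1^2,\qquad\Pi_2:=\rho v_1v_2=v_1\psi_x.
\end{equation}
Let $\cC$ be the set where $U$ has an approximate limit, and let $U$ denote that limit. Since $\psi$ is Lipschitz, it is differentiable at every point where $\nabla\psi$ has an approximate limit, in particular on $\cC$. We use three standard facts from \cite[Sections 3.7, 3.9, 3.11]{AFP}.
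\begin{itemize}
\item[(F1)] Outside an $\cH^1$-null set, every point is either in $\cC$ or a jump point, with a unit normal $\nu$ and traces $U^+\ne U^-$. The jump part of $DU$ is $[U]\otimes\nu\,\cH^1$, where $[U]=U^+-U^-$.
\item[(F2)] For almost every $y$, $U(\cdot,y)\in BV_{\rm loc}(\R)$, and its one-sided limits satisfy the following at every $x$. Either $(x,y)\in\cC$ and $U(x\pm)=U(x,y)$, or $(x,y)$ is a jump point, $\nu$ can be oriented so that $\nu_1>0$, and $U(x\pm)=U^\pm$. For any $F\in BV_{\rm loc}(\R^2)$, one has $|\pa_xF|=\int|DF(\cdot,y)|\,dy$.
\item[(F3)] If $F\in BV_{\rm loc}(\R^2)$, then $|DF|$ vanishes on the set where the approximate limit of $F$ is $0$.
\end{itemize}

Fix $y$ as in (F2) and let $f=\psi(\cdot,y)$, so that $f'(x\pm)=(\rho v_2)(x\pm)$. We often omit $y$ from the notation. A \emph{well at level $t$} is a component $(\alpha,\beta)$ of $\{f<t\}$. It is bounded by Lemma~\ref{lem_top}, and $f(\alpha)=f(\beta)=t$.

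Call a level $s$ \emph{ordinary} if $(x,y)\in\cC$ and $f'(x)\neq0$ whenever $f(x)=s$. Almost every level is ordinary, by Sard's theorem for Lipschitz functions of one variable. At an ordinary level, each point of $f^{-1}(s)$ is an end of exactly one well at that level.

Given a well $(\alpha,\beta)$ at level $t$ and a point $x_0$ in it, let $(\alpha_s,\beta_s)$ be the well at level $s\in(f(x_0),t]$ that contains $x_0$. The functions $\alpha_s,\beta_s$ are left-continuous in $s$, and $\alpha<\alpha_s<\beta_s<\beta$ for $s<t$.

\begin{lemma}\label{lem_line}
For almost every $y$ the following hold.
\begin{itemize}
\item[(a)] For every well $(\alpha,\beta)$, the states $U(\alpha+)$ and $U(\beta-)$ have the same $B$ and $S$.
\item[(b)] At every local maximum point $x$ of $f$, the function $\psi$ is differentiable at $(x,y)$, and $v_2(x\pm)=0$, $\psi_y(x,y)=-(\rho v_1)(x\pm)$.
\item[(c)] The measure $|D\Pi_1(\cdot,y)|$ vanishes on the set of local maximum points of $f$.
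\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\sigma,\Phi$ be as in Lemma~\ref{lem_bern}. The ends of a well lie on the boundary of one component of the sublevel set. Hence $\Phi(\alpha_s)=\Phi(\beta_s)$ for almost every $s$, and then for every $s$ by left-continuity. At an ordinary level, taking left derivatives in $s$ and using $\Phi_x=\sigma f'$ gives $\sigma(\alpha_s)=\sigma(\beta_s)$. Now let $s\uparrow t$ through ordinary levels.

(b) This is clear if $(x,y)\in\cC$. By (F1), \eqref{euler}, Lemma~\ref{lem_bern} and \textbf{(H2)}, at $\cH^1$-almost every jump point we have
\[
[\rho v]\cdot\nu=0,\qquad[B\rho v]\cdot\nu=[S\rho v]\cdot\nu=0,\qquad[v]\cdot\nu^\perp\ge0.
\]
These relations therefore hold at all jump points of almost every line. Let $(x,y)$ be such a point, with $\nu_1>0$, and write $[\rho v]=\kappa\nu^\perp$. At a local maximum, $f'(x+)\le0\le f'(x-)$, so $\kappa\le0$.

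If $v^\pm\cdot\nu\neq0$, then $U^\pm$ have the same $B$ and $S$, and $[\rho v]\cdot[v]=\kappa[v]\cdot\nu^\perp\le0$. This contradicts Lemma~\ref{lem_E}. So $v^\pm=k^\pm\nu^\perp$, with $k^+\ge k^-$ and $k^+\le0\le k^-$. Thus $v^\pm=0$, and $\nabla\psi$ has approximate limit $0$ at $(x,y)$. This proves (b).

(c) Let $\mathcal N$ be the set where $\Pi_2$ has approximate limit $0$. By (F3) and \eqref{mom}, $|\pa_x\Pi_1|(\mathcal N)=0$. By (F2), $|D\Pi_1(\cdot,y)|$ vanishes on the slice of $\mathcal N$ for almost every $y$. The proof of (b) shows that $\psi_x$ has approximate limit $0$ at the local maximum points, so they belong to this slice.
\end{proof}

For $x\in\R$, let $[l(x),r(x)]$ be the component of $\{f\le f(x)\}$ containing $x$. A component $J=[l,r]$ of some set $\{f\le t\}$ is called a \emph{junction} if
\[
Z_J:=\{x\in(l,r):f(x)=t\}\neq\emptyset.
\]
The points of $Z_J$ are local maxima, and $(l,r)\setminus Z_J$ is a union of wells at level $t$, which we call the wells of $J$. A function has only countably many local maximum values, so there are countably many junctions. Apart from the ends of junctions, each $x$ is of exactly one of the following three types:
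\begin{itemize}
\item $l(x)=r(x)=x$;
\item $x\in Z_J$ for some junction $J$;
\item $(l(x),r(x))$ is a well and $x$ is one of its ends.
\end{itemize}
Let $A_y$ be the set of points of the third type. For $x\in A_y$, let $x^*$ be the other end of the well, and let $U^*$ be the limit of $U$ at $x^*$ from inside the well. By Lemmas~\ref{lem_E} and~\ref{lem_line}(a), $E(U,\overline{U^*})\ge0$ almost everywhere on $A_y$.

To compare wells on neighboring lines we use the running maximum
\[
N(\lambda,x,y):=\max\{\psi(x',y):x'\text{ between }\lambda\text{ and }x\},\qquad w:=N-\psi(x,y)\ge0.
\]
Both functions are Lipschitz in $(\lambda,x,y)$. For almost every $y$, the derivative $N_y$ exists for almost every $(\lambda,x)$. Where it exists,
\begin{equation}\label{Ny}
N_y(\lambda,x,y)=\psi_y(x',y)
\end{equation}
for every maximum point $x'$ at which $\psi$ is differentiable. Indeed, $N(\lambda,x,\cdot)\ge\psi(x',\cdot)$ with equality at $y$.

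\begin{lemma}\label{lem_junction}
For almost every $y$ and every junction $J$, the one-sided limits of $\Pi_1$ at all points of $Z_J$ have a common value $\Pi_J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_line}(c), $\Pi_1$ has no jump at the points of $Z_J$. Let $(\alpha,\beta)$ be a well of $J$ with both ends in $Z_J$. Choose $\lambda<\alpha$ and $x>\beta$ in $J$ such that $N_y(\lambda,x,y)$ exists. Then \eqref{Ny} and Lemma~\ref{lem_line}(b) give $(\rho v)(\alpha+)=(\rho v)(\beta-)$. By Lemmas~\ref{lem_line}(a) and~\ref{lem_E}, $U(\alpha+)=U(\beta-)$. So the measure $D\Pi_1(\cdot,y)$ gives zero mass to $(\alpha,\beta)$. An interval between two points of $Z_J$ is a disjoint union of such wells and of a subset of $Z_J$, so it has zero mass too.
\end{proof}

\section{Constructing a horizontal perturbation}\label{sec4}

The goal of this section is the following inequality.

\begin{proposition}\label{prop_main}
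Let $G\in C^1_c(\R)$ be nonnegative, and let $\eta\geq0$ be a Lipschitz function on $\R$ with compact support. Then
\begin{equation}\label{main}
\int_\R\eta(y)\int_{A_y}G(x+x^*)\,E(U,\overline{U^*})\,dx\,dy\le2\|G\|_{L^1}\int_{\R^2}|\eta'(y)|\,|\Pi_2|\,dx\,dy.
\end{equation}
\end{proposition}

Let $g(s)=\int_{-\infty}^sG$. Fix $T\in\R$, and let $\chi$ be equal to $1$ on $(-\infty,T]$, equal to $0$ on $[T+1,\infty)$, and affine in between. For $0<\eps<1$ define
\[
\zeta_\eps:=\Big(1-\frac w\eps\Big)_+,\qquad X_\eps(x,y):=\int_\R\sgn(x-\lambda)\,G(x+\lambda)\,\zeta_\eps(\lambda,x,y)\,d\lambda.
\]
The function $X_\eps$ is locally Lipschitz. We will test \eqref{mom} with $\chi(\psi)\eta X_\eps$. Since $w=0$ exactly when $\lambda\in[l(x),r(x)]$, as $\eps\to0$ we have
\[
X_\eps\to X:=\int_{l(x)}^{r(x)}\sgn(x-\lambda)\,G(x+\lambda)\,d\lambda,\qquad |X_\eps|\le\|G\|_{L^1}.
\]
On $A_y$ one has $X=g(2x)-g(x+x^*)$, which is where the midpoint of the well appears.

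For fixed $(\lambda,y)$, let $\cW(\lambda)$ be the family of components of $\{x:w(\lambda,x,y)>0\}$. Each $W\in\cW(\lambda)$ is a well that does not contain $\lambda$, and on it $N$ equals the level $t_W$ of the well. Denote by $x_n$ the end of $W$ nearer to $\lambda$, and by $x_f$ the farther one. Either $x_n=\lambda$, or $x_n$ is a local maximum point of $f$. \emph{Values at $x_n$ and $x_f$ always mean limits from inside $W$.} Set
\[
\Theta_W(x):=p(x)-p_\infty+(\rho v_1)(x_n)\,v_1(x).
\]
Then $\Theta_W(x_n)=\Pi_1(x_n)$, and the definition of $E$ gives
\begin{equation}\label{theta}
\Pi_1(x_n)-\Theta_W(x_f)=E\big(U(x_n),\overline{U(x_f)}\big)-(\rho v_2)(x_n)\,\big(v_2(x_n)+v_2(x_f)\big).
\end{equation}
Finally, let $\cL:=\Pi_1\pa_x+\Pi_2\pa_y$ and
\begin{equation}\label{defP}
\begin{split}
P(y):={}&\int_\R\chi(f)\,\Pi_1\,\big[2G(2x)-G(x+l(x))-G(x+r(x))\big]\,dx\\
&+\int_\R\sum_{W\in\cW(\lambda)}\chi(t_W)\big[G(x_f+\lambda)\Theta_W(x_f)-G(x_n+\lambda)\Pi_1(x_n)\big]\,d\lambda.
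\end{split}
\end{equation}
We evaluate $P$ in two ways. The two lemmas are proved in Section~\ref{subsec}.

\begin{lemma}\label{lem_identity}
The sums and integrals in \eqref{defP} converge absolutely for almost every $y\in\operatorname{supp}\eta$, and
\[
-\int_\R\eta P\,dy=\int_{\R^2}\Big(X\,\cL\big(\chi(\psi)\eta\big)+2G(2x)\,\chi(\psi)\,\eta\,\Pi_1\Big)\,dx\,dy.
\]
\end{lemma}

\begin{lemma}\label{lem_sign}
For almost every $y\in\operatorname{supp}\eta$,
\[
-P(y)\ge\int_{A_y}\chi(f)\,G(x+x^*)\,E(U,\overline{U^*})\,dx.
\]
\end{lemma}

Since $\psi_y=-\rho v_1$, we have the identity
\begin{equation}\label{Lpsi}
\cL\psi=(p-p_\infty)\,\psi_x,
\end{equation}
which is used in both proofs below.

\begin{proof}[Proof of Proposition~\ref{prop_main}]
We may assume that the right side of \eqref{main} is finite. Let $\operatorname{supp}G\subset[-a,a]$, and take $T>\max\{\psi(x,y):|x|\le a,\ y\in\operatorname{supp}\eta\}$. By the two lemmas and \eqref{Lpsi},
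\[
\int\eta\int_{A_y}\chi(f)\,G(x+x^*)E(U,\overline{U^*})\le\int X\eta\,\chi'(\psi)\psi_x\,(p-p_\infty)+\int X\chi(\psi)\,\eta'\,\Pi_2+\int2G(2x)\,\eta\,\Pi_1.
\]
Call the three terms on the right $I_1,I_2,I_3$.

If $X(x,y)\ne0$, then $[l(x),r(x)]$ contains some $\lambda$ with $|x+\lambda|\le a$. It therefore contains the point $(x+\lambda)/2$ of $[-a,a]$. At an ordinary level $t>T$, only one well has closure meeting $[-a,a]$, so at most two points of $f^{-1}(t)$ have $X\neq0$. The area formula on each line gives
\[
|I_1|\le2\|G\|_{L^1}\|\eta\|_{L^1}\operatorname*{ess\,sup}_{\{\psi>T\}}|p-p_\infty|.
\]
This tends to $0$ as $T\to\infty$, by \textbf{(H3)}.

Clearly $|I_2|\le\|G\|_{L^1}\int|\eta'||\Pi_2|$. For $I_3$, test \eqref{mom} with $g(2x)\,\xi(x/R)\,\eta(y)$, where $\xi\in C^1_c$ equals $1$ near $0$, and let $R\to\infty$. Since $\Pi_1\to0$ at infinity, we get $I_3=-\int g(2x)\eta'\Pi_2$. So $I_3$ obeys the same bound as $I_2$. Letting $T\to\infty$ gives \eqref{main} by monotone convergence.
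\end{proof}

\subsection{Proof of the two lemmas}\label{subsec}

\begin{proof}[Proof of Lemma~\ref{lem_identity}]
\textbf{Step 1.} We first check that everything takes place in a fixed bounded set. Suppose that $y\in\operatorname{supp}\eta$, $x+\lambda\in\operatorname{supp}G$ and $N(\lambda,x,y)\le T+2$. The last condition holds whenever $\psi\le T+1$ and $w\le\eps$. The segment from $(\lambda,y)$ to $(x,y)$ lies in $\{\psi\le T+2\}$, and its midpoint lies in a fixed compact rectangle $Q$.

Choose $T'>\max(T+2,\max_Q\psi)$, and let $K$ be the component of $\{\psi<T'\}$ containing $Q$. Then $K$ is bounded and contains the segment. It also contains any well of $\cW(\lambda)$ whose closure contains $x$. So $\chi(\psi)\eta X_\eps$ has compact support, and all the points and wells that contribute below lie in $K$, independently of $\eps$.

\textbf{Step 2.} Testing \eqref{mom} gives $\int\cL(\chi(\psi)\eta X_\eps)=0$. Since $\zeta_\eps=1$ at $\lambda=x$,
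\begin{equation}\label{LX}
\cL X_\eps=\Pi_1\Big[2G(2x)+\int\sgn(x-\lambda)G'(x+\lambda)\zeta_\eps\,d\lambda\Big]+\int\sgn(x-\lambda)G(x+\lambda)\,\cL\zeta_\eps\,d\lambda.
\end{equation}
The bracket is bounded, and converges pointwise to $4G(2x)-G(x+l(x))-G(x+r(x))$.

We have $\nabla\zeta_\eps=0$ almost everywhere on $\{w=0\}$. Consider a well $W\in\cW(\lambda)$. For almost every $(\lambda,y)$, $\psi$ is differentiable at $(x_n,y)$, with $\psi_y=-(\rho v_1)(x_n)$. This follows from (F2) if $x_n=\lambda$, and from Lemma~\ref{lem_line}(b) otherwise. By \eqref{Ny}, almost everywhere on $W$ we have $N_x=0$ and $N_y=-(\rho v_1)(x_n)$. Hence, by \eqref{Lpsi},
\[
\cL w=v_1\psi_xN_y-(p-p_\infty)\psi_x=\Theta_W\,w_x,\qquad\text{and so}\qquad\cL\zeta_\eps=\Theta_W\,\pa_x\zeta_\eps.
\]

\textbf{Step 3.} Put $H(x)=G(x+\lambda)\chi(f(x))\Theta_W(x)$. This function has bounded variation on $W$, and $1-\zeta_\eps$ vanishes at both ends of $W$. Therefore
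\[
\int_W\sgn(x-\lambda)\,H\,\pa_x\zeta_\eps\,dx=\sgn(x_f-x_n)\int_W(1-\zeta_\eps)\,dH\ \longrightarrow\ H(x_f)-H(x_n).
\]
These quantities are bounded by $|DH|(W)\le C\big(|W|+|DU(\cdot,y)|(W)\big)$. The wells of $\cW(\lambda)$ are disjoint. By Step 1 and (F2), the sum of these bounds over the contributing wells is integrable in $(\lambda,y)$.

We may thus multiply \eqref{LX} by $\chi(\psi)\eta$, integrate, and pass to the limit by dominated convergence. The result is $\int\eta P+\int2G(2x)\chi(\psi)\eta\Pi_1$. The remaining part of $\int\cL(\chi(\psi)\eta X_\eps)$ converges to $\int X\cL(\chi(\psi)\eta)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_sign}]
We split the first integral in \eqref{defP} according to the type of $x$, and the second according to whether $x_n=\lambda$. Points with $l(x)=r(x)$ contribute nothing.

$\bullet$ \emph{Points of $A_y$ and wells with $x_n=\lambda$.} Discard the countable set of $\lambda$ that are ends of junctions or of their wells. Then $\cW(\lambda)$ contains a well with $x_n=\lambda$ if and only if $\lambda\in A_y$. This well is unique, and $x_f=\lambda^*$. Rename $\lambda$ as $x$ and add the integral over $A_y$ from the first line of \eqref{defP}. The terms with $G(2x)$ cancel, and by \eqref{theta} we are left with
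\[
-\int_{A_y}\chi(f)\,G(x+x^*)\,E(U,\overline{U^*})\,dx+\int_{A_y}\chi(f)\,G(x+x^*)\,(v_2+v_2^*)\,f'\,dx.
\]
The second integral is zero. Indeed, by the area formula it equals
\[
\int_\R\chi(t)\sum_{x\in A_y,\ f(x)=t}G(x+x^*)\,(v_2+v_2^*)\,\sgn f'(x)\,dt,
\]
and at an ordinary level the two ends of each well give opposite terms.

$\bullet$ \emph{Junctions.} A well $W=(\alpha,\beta)$ belongs to $\cW(\lambda)$ with $x_n\ne\lambda$ exactly when it is a well of a junction $J=[l,r]$ and either $\lambda\in[l,\alpha)$ or $\lambda\in(\beta,r]$. In both cases $x_n\in Z_J$. So $\Pi_1(x_n)=\Pi_J$ by Lemma~\ref{lem_junction}, and $v_2(x_n)=0$ by Lemma~\ref{lem_line}(b). Then \eqref{theta}, together with Lemmas~\ref{lem_line}(a) and~\ref{lem_E}, gives $\Theta_W(x_f)\le\Pi_J$.

Let $t$ be the level of $J$. Since $G\ge0$, the contribution of $W$ to $P$ is at most
\begin{multline*}
\chi(t)\,\Pi_J\Big(\int_l^\alpha\big[G(\beta+\lambda)-G(\alpha+\lambda)\big]d\lambda+\int_\beta^r\big[G(\alpha+\lambda)-G(\beta+\lambda)\big]d\lambda\Big)\\
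=\chi(t)\,\Pi_J\,\big(k(\beta)-k(\alpha)\big),
\end{multline*}
where $k(x):=g(2x)-g(x+l)-g(x+r)$. The contribution of $Z_J$ to the first line of \eqref{defP} is $\chi(t)\Pi_J\int_{Z_J}k'$. The total contribution of $J$ is therefore at most
\[
\chi(t)\,\Pi_J\int_l^rk'\,dx=0,
\]
because $k(l)=k(r)=-g(l+r)$. Summing over the junctions completes the proof.
\end{proof}

\section{Proof of the symmetry result}\label{sec5}

The hypotheses are invariant under rotations, so Sections~\ref{sec3} and~\ref{sec4} apply to the lines of any direction.

\begin{proposition}\label{prop_mirror}
For almost every direction and almost every line in that direction, the following holds. In coordinates in which the line is horizontal, every well $(\alpha,\beta)$ satisfies
\begin{equation}\label{mirror}
U(\alpha+)=\overline{U(\beta-)}.
\end{equation}
\end{proposition}

\begin{proof}
For a unit vector $e$, let $F_R(e)=R^{-1}\int_{\{R<|z\cdot e^\perp|<2R\}}|v|^2$. By Fubini's theorem and \textbf{(H3)},
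\[
\int_{\mathbb S^1}F_R(e)\,de\le C\int_{|z|>R}\frac{|v|^2}{|z|}\,dz\le CR^{\theta-1}.
\]
By Fatou's lemma, $\liminf_{R\to\infty}F_R(e)=0$ for almost every $e$. Take such an $e$ as the horizontal direction. Apply \eqref{main} with $\eta$ equal to $1$ on $[-R,R]$, equal to $0$ outside $[-2R,2R]$, and affine in between. The right side is at most $C\|G\|_{L^1}F_R(e)$.

Since $G$ is arbitrary, Lemma~\ref{lem_E} shows that, for almost every $y$, $U=\overline{U^*}$ almost everywhere on $A_y$. The Lipschitz function $f$ maps null sets to null sets, so \eqref{mirror} holds for the wells at almost every level. For an arbitrary well at level $t$, apply this to $(\alpha_s,\beta_s)$ and let $s\uparrow t$ through ordinary levels.
\end{proof}

We now use a theorem of Bourgain--Korobkov--Kristensen \cite{BKK}. It states that if $\nabla\psi$ has bounded variation in a disk, then almost every level set of $\psi$ in the disk is a finite disjoint union of Lipschitz Jordan curves and simple arcs, whose unit tangent vectors have bounded variation.

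Let $\mathcal T$ be the set of $t$ for which this holds in every $D_k$, $k\in\mathbb N$, and for which $\cH^1$-almost every point of $\{\psi=t\}$ belongs to $\cC$ and satisfies $\nabla\psi\neq0$. By the coarea formula, $\R\setminus\mathcal T$ is a null set.

\begin{proposition}\label{prop_circle}
If $t\in\mathcal T$, every component $K$ of $\{\psi<t\}$ is a disk, and $|\nabla\psi|$ equals a positive constant $\cH^1$-almost everywhere on $\pa K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_top}, $\pa K$ is contained in one of the curves above. An arc does not separate the plane, so $\pa K$ is a Jordan curve and $K$ is its interior. Parametrize $\pa K$ by arclength as $z(s)\in\mathbb C$. Its tangent $\tau(s)$ is continuous outside a countable set.

A \emph{chord} is an open segment in $K$ with both ends on $\pa K$. It is a well on the line that contains it. Call a chord \emph{regular} if, at both of its ends, $\tau$ is continuous and not parallel to the chord.

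\textbf{Step 1.} We claim that near the two ends of a regular chord, $\pa K$ lies on a single circle. Near each end, $\pa K$ is a graph with small Lipschitz constant, transversal to the chord. So there are small open arcs $\Gamma_1,\Gamma_2$ around the two ends with two properties. Every pair $(z(s),z(s'))\in\Gamma_1\times\Gamma_2$ spans a chord transversal to both arcs, and the pair depends in a bi-Lipschitz way on the line through it.

By Proposition~\ref{prop_mirror} and Fubini's theorem, for almost every $(s,s')$ the nonzero vectors $\nabla\psi(z(s))$ and $\nabla\psi(z(s'))$ are mirror images in the perpendicular bisector of the chord. They are normal to $\pa K$, so $\tau(s)\tau(s')/(z(s')-z(s))^2$ is real. Thus
\[
\pa_{s'}\operatorname{Im}\frac{\tau(s)}{z(s')-z(s)}=0\quad\text{for almost every }(s,s').
\]
For almost every $s$, this imaginary part is therefore constant in $s'$, and the constant is nonzero by transversality. This says that $\Gamma_2$ lies on a circle through $z(s)$. The circle is determined by $\Gamma_2$, so it contains $\Gamma_1$ as well.

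\textbf{Step 2.} Fix a point $z_0\in\pa K$ at which $\tau$ is continuous. Almost every ray from $z_0$ that points into $K$ begins with a regular chord, by Sard's theorem for the locally Lipschitz function $\arg(z(s)-z_0)$. The circles given by Step 1 for these chords all contain an arc of $\pa K$ around $z_0$, so they coincide. This circle is tangent to $\pa K$ at $z_0$, and the other ends of the chords are dense in it. Hence it is contained in the Jordan curve $\pa K$, and must equal it.

All chords of a disk are regular. So $|\nabla\psi(z(s))|=|\nabla\psi(z(s'))|$ for almost every $(s,s')$, which gives the last assertion.
\end{proof}

It remains to show that the disks are concentric, which uses the sign of $\omega$ once more.

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thmA}}}]
Fix a point $z_0$. For $t>\psi(z_0)$, let $K_t$ be the component of $\{\psi<t\}$ containing $z_0$. Since $K_t=\bigcup_{s<t}K_s$, every $K_t$ is a disk. These disks exhaust the plane as $t\to\infty$.

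For $t\in\mathcal T$, let $j(t)>0$ be the value of $|\nabla\psi|$ on $\pa K_t$. The Gauss--Green formula for $BV$ functions gives
\[
\omega(K_t)=j(t)\int_{\pa K_t}\rho^{-1}\,d\cH^1.
\]
The left side is nondecreasing in $t$. So if $t_0\in\mathcal T$ and $\psi(z_0)<t_0<T$, then $j$ is bounded below by a positive constant on $\mathcal T\cap(t_0,T)$.

Choose a direction as in Proposition~\ref{prop_mirror}, and a line in that direction that meets $K_{t_0}$. Let $(\alpha_t,\beta_t)$ be its intersection with $K_t$, for $t>t_0$. By Fubini's theorem we may choose the line so that Lemma~\ref{lem_line} and \eqref{mirror} hold on it, and so that $|\nabla\psi|=j(t)$ at the point $\beta_t$ for almost every $t$. The line crosses $\pa K_t$ at an angle that is bounded below for $t\in(t_0,T)$. Hence $f'(\beta_t)\ge c>0$ for almost every $t\in(t_0,T)$. Taking limits from below and using \eqref{mirror}, we obtain
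\begin{equation}\label{slope}
f'(\beta_t-)=-f'(\alpha_t+)>0\qquad\text{for every }t>t_0.
\end{equation}

If $\beta_t$ were not right-continuous at some $t$, then $\beta_t$ would be a local maximum point of $f$. This is impossible by \eqref{slope} and Lemma~\ref{lem_line}(b). The same applies to $\alpha_t$, so both functions are continuous. By \eqref{slope}, the left derivative of $\alpha_t+\beta_t$ is zero at every $t>t_0$, and so $\alpha_t+\beta_t$ is constant.

Repeating this in a second direction and letting $t_0\downarrow\psi(z_0)$, we find that the disks $K_t$ have a common center $z_*$ and a continuous radius. The circles $\pa K_t$ then fill the complement of $\bigcap_t\overline{K_t}$, and on this intersection $\psi\le\psi(z_0)$. Therefore $\{\psi<t\}=K_t$ for all $t>\psi(z_0)$.

Since $z_0$ was arbitrary, $\psi$ is a nondecreasing function of $|z-z_*|$. It attains its minimum on a closed disk $\Delta$, possibly a point. By \eqref{slope}, $\nabla\psi\neq0$ almost everywhere outside $\Delta$. In $\Delta$ we have $v=0$, so $p$ is constant there.

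For $\sigma=B$ or $S$, the relation $\nabla\Phi=\sigma\nabla\psi$ shows that $\Phi$ is radial, and hence that $\sigma$ is radial outside $\Delta$. By Lemma~\ref{lem_E}, a state with $M\le1$ is determined, up to a rotation of $v$, by $B$, $S$ and $|\rho v|=|\nabla\psi|$. Thus $p$ and $\rho$ are radial outside $\Delta$, and $v=\rho^{-1}\nabla^\perp\psi$ has the stated form.
\end{proof}

\section{Proof of the flexibility result}\label{sec6}

We surround gas at rest by a potential flow, which we construct in the hodograph plane.

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thmB}}}]
Fix the constant $S$ so that $p=\rho^\gamma/\gamma$. In the exterior flow we take $B=1/(\gamma-1)$. Then $\rho$ and $M$ are functions of the speed $q$:
\[
\rho^{\gamma-1}=1-\tfrac{\gamma-1}2q^2,\qquad M^2=\frac{q^2}{\rho^{\gamma-1}},\qquad\frac{\rho'}\rho=-\frac{M^2}q.
\]
The function $M$ increases from $0$ to $\infty$ on $[0,q_{\max})$, where $q_{\max}^2=2/(\gamma-1)$.

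\textbf{Step 1.} Write $v=qe$ with $e=(\cos\vartheta,\sin\vartheta)$. Suppose that $z=\nabla_v\Lambda$ is a diffeomorphism, where $\Lambda$ is defined locally up to a constant. Its inverse $v(z)$ has the symmetric Jacobian $Dv=(D^2\Lambda)^{-1}$, so it is irrotational. Moreover $\dv(\rho v)=\rho\,(\operatorname{tr}Dv-M^2\,e\cdot Dv\,e)$, and this vanishes exactly when
\begin{equation}\label{hodo}
\Lambda_{qq}+(1-M^2)\big(q^{-1}\Lambda_q+q^{-2}\Lambda_{\vartheta\vartheta}\big)=0.
\end{equation}
The momentum equation then follows from the constancy of $B$.

For $m\ge2$ we take $\Lambda=-\vartheta+\delta F(q)\sin m\vartheta$. Setting $H=qF'-m^2F$ and $Y=qF'-F$, equation \eqref{hodo} becomes $q^2F''=(M^2-1)H$. By the Frobenius method, it has a solution on $[0,q_{\max})$ of the form $F=q^m\tilde F(q^2)$, with $\tilde F$ analytic and $\tilde F(0)=1$. In particular, $F\sin m\vartheta$ is an analytic function of $v$ for $|v|<q_{\max}$.

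Direct differentiation gives $qY'=(M^2-1)H$ and $q(\rho H)'=-m^2\rho Y$. Hence $\Psi=\rho H$ solves Chaplygin's equation
\[
\Big(\frac q\rho\,\Psi'\Big)'+m^2\,\frac{M^2-1}{\rho q}\,\Psi=0.
\]
Fix a nondegenerate compact interval of speeds on which $M_1<M<M_2$. By Sturm's comparison theorem, for all large $m$ the function $H$ has a zero $q_0$ in this interval. We have $Y(q_0)\ne0$, since otherwise $F(q_0)=F'(q_0)=0$.

\textbf{Step 2.} For $\delta=0$, the map $v\mapsto\nabla_v\Lambda=-v^\perp/|v|^2$ is a diffeomorphism from $\{0<|v|\le q_0\}$ onto $\{|\xi|\ge1/q_0\}$, with inverse $v=\xi^\perp/|\xi|^2$. In the variable $\xi$, the map for general $\delta$ is $z=\xi+\delta V(\xi)$, where $V$ is bounded with bounded derivatives. Extend $V$ to $\R^2$ with the same properties. For small $\delta\neq0$, the map $\xi+\delta V(\xi)$ is then a diffeomorphism of $\R^2$.

We obtain an analytic potential flow outside the curve $\Gamma=\nabla_v\Lambda(\{q=q_0\})$. It is $m$-fold symmetric, and it satisfies $|v|\le q_0$ and $|v|=O(1/|z|)$. From $z=\Lambda_q\,e+q^{-1}\Lambda_\vartheta\,e^\perp$ we compute
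\[
q\,\pa_\vartheta z=\big(1+\delta mY\cos m\vartheta\big)\,e+\delta H\sin m\vartheta\;e^\perp.
\]
At $q=q_0$ the last term vanishes. So $\Gamma$ is a streamline, with unit tangent $e$ and radius of curvature $q_0^{-1}(1+\delta mY(q_0)\cos m\vartheta)$. For small $\delta\neq0$ it is convex and is not a circle.

\textbf{Step 3.} The speed equals $q_0$ along $\Gamma$, so the pressure is constant there. Fill the interior of $\Gamma$ with gas at rest, with that pressure and the same $S$. No mass crosses $\Gamma$ and $p$ is continuous across it, so \eqref{euler} holds in $\R^2$, and \eqref{entropy} holds with equalities. The vorticity is $q_0$ times arclength on $\Gamma$, hypotheses \textbf{(H1)}--\textbf{(H3)} hold, and $\sup M=M(q_0)\in(M_1,M_2)$.
\end{proof}

\end{document}
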